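\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\calS}{\mathcal S}
\newcommand{\calX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\fl}{\mathrm{flat}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\re}{Re}

\title{Convergence of Kikuchi matrices of arbitrary tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

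\begin{document}
\maketitle

\begin{abstract}
Kikuchi matrices are usually analyzed for random tensors. We show that their two main features survive when all randomness is removed. First, for every symmetric tensor of even order in dimension $n$, the norm of the Kikuchi matrix converges to the injective norm within $\operatorname{polylog} n$ levels, with the error measured relative to the first level. This follows from a de Finetti theorem for measurements with bounded partial transpose, which also gives $\mathsf{QMA}^{\mathrm{LOCC}}(2)=\mathsf{QMA}$. Second, the trade-off between running time and signal strength that is known for tensor PCA and random constraint satisfaction holds, up to polylogarithmic factors in the exponent, for every instance obeying a deterministic spread condition. Finally, we prove a conjectured concentration inequality for $\ell_p$ injective norms of even-order tensors whenever $p$ is at least the order.
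\end{abstract}

\section{Introduction}

The Kikuchi method replaces the maximization of a polynomial by an eigenvalue problem, whose size is set by a parameter called the level. For random inputs, the gain from raising the level is now understood in great detail. In this paper, we ask what can be said for an \emph{arbitrary} input.

Let $T\in(\R^n)^{\otimes 2r}$ be a symmetric tensor, with injective norm
\[
 \|T\|_{\inj}:=\max_{|x|=1}|\langle T,x^{\otimes 2r}\rangle|\,.
\]
Flatten $T$ to an $n^r\times n^r$ matrix, and denote the spectral norm of this matrix by $\|T\|_{\fl}$. For $a\in\binom{[\ell]}r$, let $T_a$ be the operator on $(\R^n)^{\otimes\ell}$ that applies the flattening to the slots in $a$. The \emph{Kikuchi matrix} of $T$ at level $\ell\ge r$ is
\begin{equation}\label{eq:kikuchi}
 K_\ell(T):=\binom \ell r^{-1}\sum_{a\in\binom{[\ell]}r}T_a\,.
\end{equation}
This is the many-particle form used by Hastings~\cite{Has20}. If $T$ vanishes on repeated indices, then the matrix $(T_{U\triangle V})_{U,V}$ of Wein, El Alaoui, and Moore~\cite{WEM19}, indexed by $\ell$-subsets of $[n]$, is a compression of $r!\binom\ell rK_\ell(T)$. Testing on $x^{\otimes \ell}$ and using the triangle inequality gives
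\begin{equation}\label{eq:sandwich}
 \|T\|_{\inj}\le\|K_\ell(T)\|\le\|T\|_{\fl}\,.
\end{equation}

Throughout, $n\ge3$ and $0<\eps\le1/2$. The letters $c,C$ denote positive universal constants that may change from line to line, and subscripts indicate dependence on parameters.

\paragraph{Tensor PCA and constraint satisfaction.}
In tensor PCA, one observes $\lambda x^{\otimes 2r}+G$, where $x$ is a unit vector and $G$ is a standard symmetric Gaussian tensor. Level $\ell$ recovers $x$ once
\begin{equation}\label{eq:pca}
 \lambda\gtrsim n^{r/2}\,\ell^{-(r-1)/2}\,.
\end{equation}
Similarly, level $\ell$ refutes a random constraint satisfaction problem (CSP) of arity $2r$ once the number of constraints satisfies
\begin{equation}\label{eq:csp}
 m\gtrsim n\,(n/\ell)^{r-1}\,.
\end{equation}
Both statements were first proved with extra logarithmic factors~\cite{RRS17,WEM19,Has20}, which were removed in~\cite{KX26,SH26}. We refer to~\eqref{eq:pca} and~\eqref{eq:csp} as the \emph{Kikuchi trade-off}.

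\paragraph{Prior work.}
Our starting point is the work of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti, and Wang~\cite{BKNPW26}, who identified the limiting spectrum of Gaussian Kikuchi matrices at each fixed level and bounded their norms. Their proofs, like those cited above, rest on cancellations between independent random coefficients. For CSPs, one may let an adversary choose the hypergraph if the signs are random~\cite{GKM22}, or the signs if the hypergraph is random~\cite{dT23}.

Much less is known with no randomness. General convergence results for hierarchies such as~\eqref{eq:kikuchi} need a level that is polynomial in $n$~\cite{CKMR07,BKS17}. Polylogarithmic levels were known to suffice under positivity assumptions. Barak, Kelner, and Steurer~\cite{BKS14} showed this for the sum-of-squares hierarchy and polynomials with nonnegative coefficients. Brand\~ao, Christandl, and Yard~\cite{BCY11} showed it for operators that come from local measurements with one-way communication. Approximation schemes for worst-case CSPs of arity $2r$ are known when there are many more than $n^{2r-1}$ constraints~\cite{AKK99,FLP16}, and under high-dimensional expansion~\cite{AJT19}.

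\subsection{Our results}

\paragraph{Convergence to the injective norm.}
Our first main result is that the gap in~\eqref{eq:sandwich} closes after polylogarithmically many levels, for every tensor.

\begin{theorem}\label{thm:convergence}
For every symmetric $T\in(\R^n)^{\otimes2r}$ and every $\ell\ge(\eps^{-1}\log n)^{C_r}$,
\[
 \|T\|_{\inj}\le\|K_\ell(T)\|\le\|T\|_{\inj}+\eps\|T\|_{\fl}\,.
\]
\end{theorem}

The scale $\|T\|_{\fl}$ cannot be avoided. For a Gaussian tensor with $r\ge2$ and a fixed level, the Kikuchi norm has the same order $n^{r/2}$ as $\|T\|_{\fl}$~\cite{BKNPW26}, whereas $\|T\|_{\inj}$ has order $\sqrt n$.

The feature of a real symmetric tensor that we use is that its flattening is unchanged by a partial transpose. For an operator $M$ on $B\otimes A$, let $M^{\pt}$ be its transpose on the factor $B$. Let $M_s$ be the operator on $B\otimes A^{\otimes N}$ that applies $M$ to $B$ and the $s$-th copy of $A$.

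\begin{theorem}\label{thm:definetti}
Let $A,B$ be complex Hilbert spaces of dimension at most $n$, and let $M$ be a Hermitian operator on $B\otimes A$ with $\|M\|\le1$ and $\|M^{\pt}\|\le1$. If $N\ge(C\eps^{-1}\log n)^{40}$, then
\[
 \lambda_{\max}\Big(\frac1N\sum_{s=1}^NM_s\Big)\le h(M)+\eps\,,\qquad
 \text{where } h(M):=\max_{|x|=|y|=1}\langle y\otimes x,M(y\otimes x)\rangle\,.
\]
\end{theorem}

Here is the reason to expect this. On a product state $x^{\otimes N}$, the operator $\prod_s(I+\delta M_s)$ acts on $B$ like a matrix exponential that depends on $x$. The bounds on $M$ and $M^{\pt}$ control the column and row variances of the fluctuations around this exponential. Together they make the fluctuations small in Frobenius norm, relative to the exponential itself. A quantity that is accurate in Frobenius norm can be pinned down by measuring a few other copies of $A$, and once it is pinned down, $B$ is unentangled from the remaining copies.

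\paragraph{The Kikuchi trade-off in the worst case.}
The dependence on $\eps$ in Theorem~\ref{thm:convergence} is too weak to recover the exponents in~\eqref{eq:pca} and~\eqref{eq:csp}. This leaves the question:
\begin{center}
\emph{Which deterministic property of an instance is responsible for the Kikuchi trade-off?}
\end{center}
For a tensor $w$ of order $k\le 2r$, write $T[w]$ for the tensor of order $2r-k$ obtained by contracting $w$ with $T$.

\begin{definition}\label{def:spread}
Let $\calX$ be a subset of the unit ball of $\R^n$ and let $\ell\ge1$. A symmetric tensor $T$ of order $2r$ is \emph{$\ell$-spread on $\calX$} if
\[
 \big\|T[v\otimes x^{\otimes(2r-1-j)}]\big\|_F^2\le\ell^{\,j-1}
 \qquad\text{for all } x\in\calX,\ |v|\le1,\ 1\le j\le r\,.
\]
\end{definition}

The case $j=1$ is a normalization. The essential point is that at most \emph{half} of the $2r$ slots are ever left open.

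\begin{theorem}\label{thm:tradeoff}
Let $r\ge2$, and let $\calX$ be a nonempty closed convex subset of the unit ball, given by its Euclidean projection map. There is a deterministic algorithm that, given $\ell$ and a tensor $T$ that is $\ell$-spread on $\calX$, finds $y\in\calX$ with
\[
 \langle T,y^{\otimes2r}\rangle\ge\max_{x\in\calX}\,\langle T,x^{\otimes2r}\rangle-\eps
\]
in time $\exp\big(\ell\,(r\eps^{-1}\log n)^C\big)$.
\end{theorem}

For example, let $T=x^{\otimes 2r}+E$, where $|x|=1$ and $E$ is any tensor that is $\ell$-spread on the ball with $\|E\|_{\inj}\le\eps$. The noise $E$ may depend on $x$ in any way. Applied to $T/2$ with accuracy $\eps/2$, the algorithm returns $y$ with $\langle x,y\rangle^{2r}\ge1-3\eps$. For $E=G/\lambda$, a standard net argument bounds the $j$-th quantity in Definition~\ref{def:spread} by $C_rn^j/\lambda^2$ with high probability. For $\ell\le n$, the spread condition then reduces to~\eqref{eq:pca}.

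For CSPs, the condition becomes a bound on codegrees. An \emph{instance} consists of a probability distribution $\mu$ on $2r$-subsets $e\subseteq[n]$ and payoff functions $\phi_e:[q]^e\to[0,1]$. The value of an assignment $\sigma\in[q]^n$ is $\E_{e\sim\mu}\,\phi_e(\sigma|_e)$.

\begin{theorem}\label{thm:csp}
Fix $r\ge2$, $q\ge2$, and $\kappa\ge1$. Suppose that $\ell\ge1$ and
\begin{equation}\label{eq:codegree}
 \mu\{e: Q\subseteq e\}\le\frac\kappa n\Big(\frac\ell n\Big)^{|Q|-1}
 \qquad\text{for all }Q\subseteq[n]\text{ with }1\le|Q|\le r\,.
\end{equation}
Then, for arbitrary payoff functions, an assignment whose value is within $\eps$ of the optimum can be found deterministically in time $\exp\big(C_{r,q,\kappa}\,\ell\,(\eps^{-1}\log n)^C\big)$.
\end{theorem}

By Chernoff's bound, a random hypergraph with $m\ge n(n/\ell)^{r-1}\log n$ edges satisfies~\eqref{eq:codegree} with $\kappa=C_r$, with high probability. Since~\eqref{eq:codegree} is easy to check, Theorem~\ref{thm:csp} implies refutation along the curve~\eqref{eq:csp}, up to polylogarithmic factors. It uses neither random signs nor expansion. For instance, it gives a quasipolynomial-time approximation scheme for every CSP of arity $4$ with $\Omega(n^2)$ constraints in which each pair of variables occurs together $O(1)$ times. Under the exponential time hypothesis, the linear dependence of the exponent on $\ell$ is optimal (Remark~\ref{rem:eth}).

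\paragraph{Concentration of tensor series.}
Let $\|T\|_p:=\max_{\|x\|_p\le1}|\langle T,x^{\otimes2r}\rangle|$. Bandeira, Gopi, Jiang, Lucca, and Rothvoss~\cite{BGJLR25} conjectured that the next inequality holds, up to polylogarithmic factors, for all $p\ge2$. They proved it when $p$ is at least twice the order of the tensors; see also~\cite{Ade25}. We halve this threshold. This reaches the case where $p$ equals the order, which is the one that arises for locally decodable codes.

\begin{theorem}\label{thm:type}
Let $T_1,\ldots,T_m\in(\R^n)^{\otimes2r}$ be symmetric, and let $g_1,\ldots,g_m$ be independent standard Gaussians. For every $p\ge2r$,
\[
 \E\Big\|\sum_ig_iT_i\Big\|_p\le C_r\,n^{\frac12-\frac1p}\sqrt{\log n}\,\Big(\sum_i\|T_i\|_p^2\Big)^{1/2}\,.
\]
\end{theorem}

\subsection{Connections and broader context}

\paragraph{Entanglement and unentangled proofs.}
A state on $B\otimes A$ is \emph{$N$-extendible} if it is a marginal of a state on $B\otimes A^{\otimes N}$ that is invariant under permuting the copies of $A$. It was shown in~\cite{BCY11} that, for polylogarithmic $N$, such a state cannot be distinguished from a separable state by local operations with one-way classical communication. To our knowledge, the corresponding statement for two-way communication (LOCC) has remained open; see the erratum to~\cite{BCY11}, and~\cite{HM13,LW14}.

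If $(M,I-M)$ is an LOCC measurement, then both of its operators are separable, so $0\preceq M^{\pt}\preceq I$. Theorem~\ref{thm:definetti} and the minimax theorem therefore settle the question, for LOCC and for all measurements with positive partial transpose.

It also follows that $\mathsf{QMA}^{\mathrm{LOCC}}(2)=\mathsf{QMA}$. Instead of two unentangled proofs, the verifier asks for one proof on $B\otimes A^{\otimes N}$, and runs the original test on $B$ and a random copy of $A$. By Theorem~\ref{thm:definetti}, a polynomial $N$ preserves soundness up to any inverse polynomial. This does not apply to $\mathsf{QMA}(2)$ in general, because the swap test has a large partial transpose.

\paragraph{Origins of the methods.}
The conditioning argument in Lemma~\ref{lem:pinning} is that of Brand\~ao and Harrow~\cite{BH13}. The fact that a matrix estimator pays for only half of the slots of a tensor goes back to Kerenidis and de Wolf~\cite{KdW04}. Bri\"et and Gopi~\cite{BG20} used it to bound Gaussian widths associated with hypergraphs, and Lemma~\ref{lem:estimator} is a version for general tensors. The long matrix products in Section~\ref{sec:tradeoff} are inspired by the chain derivations of Kothari and Manohar~\cite{KM24} for locally correctable codes. Lemma~\ref{lem:list} uses matrix multiplicative weights, as in~\cite{ACHKN18}. Controlling a function through a net for its gradients is a theme of nonlinear large deviations~\cite{CD16}.

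\paragraph{Limitations.}
Our polylogarithmic factors are large. We do not recover the exact constants or the logarithm-free bounds that are available for random inputs. The algorithm of Theorem~\ref{thm:tradeoff} uses matrices of Kikuchi type as a subroutine, and we do not show that the top eigenvalue of~\eqref{eq:kikuchi} alone achieves the same trade-off. We treat only even orders, and Theorem~\ref{thm:type} leaves the range $2\le p<2r$ open.

\subsection{Organization of the paper}

Section~\ref{sec:prelims} collects standard facts and constructs the estimators used in the last two sections. Section~\ref{sec:convergence} proves Theorems~\ref{thm:convergence} and~\ref{thm:definetti}, Section~\ref{sec:tradeoff} proves Theorems~\ref{thm:tradeoff} and~\ref{thm:csp}, and Section~\ref{sec:type} proves Theorem~\ref{thm:type}. These three sections are independent of one another.

\section{Preliminaries}\label{sec:prelims}

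We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $\|\cdot\|_F$ for the Frobenius norm. Traces are unnormalized. Running times count operations on real numbers, and a spectral decomposition is treated as a polynomial-time operation.

\subsection{Tensors and Gaussian series}

\begin{lemma}\label{lem:tensors}
Let $S\in(\R^n)^{\otimes j}$.
\begin{enumerate}
\item \textnormal{(Banach~\cite{Ban38})} If $S$ is symmetric, then $|\langle S,x_1\otimes\cdots\otimes x_j\rangle|\le\max_{|x|=1}|\langle S,x^{\otimes j}\rangle|$ for all unit vectors $x_1,\ldots,x_j$.
\item \textnormal{(Hardy--Littlewood inequality~\cite{PP81})} If $p\ge2j$, then
\[
 \|S\|_F\le C_j\max\{|\langle S,x_1\otimes\cdots\otimes x_j\rangle| : \|x_1\|_p,\ldots,\|x_j\|_p\le1\}\,.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[See~\cite{Tro12}]\label{lem:gaussian}
Let $K_i$ be Hermitian $D\times D$ matrices, let $S=\sum_iK_i^2$, and let $\theta>0$. Then
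\[
 \E\,\lambda_{\max}\Big(\sum_ig_iK_i-\frac\theta2S\Big)\le\frac{\log D}\theta
 \qquad\text{and}\qquad
 \E\Big\|\sum_ig_iK_i\Big\|^2\le C\log(2D)\,\|S\|\,.
\]
\end{lemma}

Both bounds come from $\E\tr\exp(\theta\sum_ig_iK_i-\theta^2S/2)\le D$, a consequence of Lieb's concavity theorem.

We identify a state with its density matrix, and write $\mathrm D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$. We will use Pinsker's inequality $\mathrm D(\rho\|\sigma)\ge\frac12\|\rho-\sigma\|_1^2$, where $\|\cdot\|_1$ is the trace norm, and the Golden--Thompson inequality $\tr e^{X+Y}\le\tr e^Xe^Y$.

\subsection{Kikuchi estimators}

\begin{definition}\label{def:twosided}
A \emph{two-sided form} is a real function $P(u_1,\ldots,u_k)$ that is affine in each argument $u_i\in\R^n$, together with a labeling of each argument as \emph{left} or \emph{right}. Fix an integer $L\ge k$ and a point $x$ in the unit ball. In the \emph{left experiment}, the right arguments equal $x$, and the left arguments are independent copies of $x+\sqrt{6/L}\,g$, where $g$ is a standard Gaussian vector. The \emph{right experiment} exchanges the two sides. Set
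\[
 V_L(P,x):=\E_{\mathrm{left}}P^2+\E_{\mathrm{right}}P^2\,.
\]
\end{definition}

The next lemma produces a matrix that estimates $P(x,\ldots,x)$, with a second moment in which the two sides are never noisy at the same time.

\begin{lemma}\label{lem:estimator}
Let $D=(n+2)^{kL}$ and fix the labeling. There are unit vectors $\psi_x\in\R^D$ and a linear map $P\mapsto\widehat P$ into symmetric $D\times D$ matrices, computable in time $D^{C}$, such that for all $|x|\le1$,
\[
 \langle\psi_x,\widehat P\psi_x\rangle=P(x,\ldots,x)\qquad\text{and}\qquad|\widehat P\psi_x|^2\le e^4\,V_L(P,x)\,.
\]
\end{lemma}

\begin{proof}
Let $\xi=(1,x,\sqrt{1-|x|^2})/\sqrt2$, a unit vector in $\R^{n+2}$, and let $e_0$ be the first basis vector. To an affine function $f(y)=b+\langle u,y\rangle$, associate the matrix $Z=2e_0(b,u,0)^\top$. Since $b^2\le2f(x)^2+2|u|^2$,
\[
 \langle\xi,Z\xi\rangle=f(x)\,,\qquad|Z\xi|^2=2f(x)^2\,,\qquad|Z^\top\xi|^2=2b^2+2|u|^2\le4f(x)^2+6|u|^2\,.
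\]
Let $\Lambda(f)$ be the average of the $L$ operators on $(\R^{n+2})^{\otimes L}$ that apply $Z$ to one slot. Then $\langle\xi^{\otimes L},\Lambda(f)\xi^{\otimes L}\rangle=f(x)$ and $|\Lambda(f)\xi^{\otimes L}|^2=(1-1/L)f(x)^2+|Z\xi|^2/L$, and likewise for the transpose. Hence
\begin{equation}\label{eq:oneslot}
 |\Lambda(f)\xi^{\otimes L}|^2\le\Big(1+\frac4L\Big)f(x)^2\,,\qquad
 |\Lambda(f)^\top\xi^{\otimes L}|^2\le\Big(1+\frac4L\Big)\E f\big(x+\sqrt{6/L}\,g\big)^2\,.
\end{equation}

A two-sided form is an element of the $k$-th tensor power of the space of affine functions. Let $K$ be the image of $P$ under the tensor product of the maps $\Lambda(\cdot)^\top$ on the left arguments and $\Lambda(\cdot)$ on the right arguments. With $\psi_x=\xi^{\otimes kL}$, we have $\langle\psi_x,K\psi_x\rangle=P(x,\ldots,x)$. The bounds~\eqref{eq:oneslot} compare positive semidefinite quadratic forms in $f$, so they tensorize. As $(1+4/L)^k\le e^4$, this gives $|K\psi_x|^2\le e^4\,\E_{\mathrm{left}}P^2$ and $|K^\top\psi_x|^2\le e^4\,\E_{\mathrm{right}}P^2$. Take $\widehat P=(K+K^\top)/2$.
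\end{proof}

\section{Convergence of Kikuchi Norms}\label{sec:convergence}

In this section, we prove Theorem~\ref{thm:definetti} and deduce Theorem~\ref{thm:convergence}. Fix $M$ as in Theorem~\ref{thm:definetti}, and write $h=h(M)$. We may assume that $\eps$ is smaller than a universal constant, and it suffices to obtain an error $C\eps$. Set
\begin{equation}\label{eq:parameters}
 \beta=\lceil\eps^{-1}\log n\rceil\,,\quad\delta=\beta^{-3}\,,\quad J=\beta^4\,,\qquad\text{so that}\quad
 J\delta=\beta\,,\quad J\delta^2=\beta^{-2}\le\eps^2\,,\quad J^2\delta^3\le1\,.
\end{equation}

We call the copies of $A$ \emph{sites}. Let $\calS_N$ be the set of permutation-invariant states on $N$ sites. We view an operator $G$ on $B\otimes A^{\otimes N}$ as a matrix whose entries $G_{bb'}$ are operators on the sites. Each $\omega\in\calS_N$ defines a Hilbert seminorm
\[
 \|G\|_\omega^2:=\omega(\tr_BG^*G)=\sum_{b,b'}\omega(G_{bb'}^*G_{bb'})\,.
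\]
We will estimate the growth in $j$ of
\[
 W_j(N):=\max_{\omega\in\calS_N}\|F_j\|_\omega^2\,,\qquad\text{where } F_j:=(I+\delta M_j)\cdots(I+\delta M_1)\,.
\]
Note that $W_0(N)\le n$, and that $W_j(N)$ is nonincreasing in $N$.

\subsection{Self-averaging}

The following approximate convexity plays the role of H\"older's inequality.

\begin{lemma}\label{lem:convex}
Let $X,Y$ be Hermitian contractions on $H\otimes A$, for a finite-dimensional space $H$, such that $X_s$ and $Y_t$ commute whenever $s\ne t$. Let $N\ge2J$, and let $\varphi$ be a nonzero positive functional on the operators on $H\otimes A^{\otimes N}$ that is invariant under permutations of the sites. Define $w(a,b)=\varphi(G^*G)$, where $G$ is a product of $a$ factors $I+\delta X_s$ and $b$ factors $I+\delta Y_s$, all on distinct sites. Then for $j\le J$, the second differences of the sequence $a\mapsto\log w(a,j-a)$ are at least $-C\delta^3$.
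\end{lemma}

\begin{proof}
By the commutation and invariance assumptions, $w(a,b)$ does not depend on the choice of sites or on the order of the factors. Fix $a+b=j-2$ and a corresponding product $G$. The state $\varphi'=\varphi(G^*\,\cdot\,G)/w(a,b)$ is invariant under permutations of the unused sites. Let $s\ne t$ be unused. For $Z,Z'\in\{X,Y\}$, put $z=\varphi'(Z_s)$ and $z'=\varphi'(Z'_t)$. Expanding,
\begin{multline*}
 \log\varphi'\big((I+\delta Z_s)(I+\delta Z'_t)^2(I+\delta Z_s)\big)=2\delta(z+z')\\
 +\delta^2\big(\varphi'(Z_s^2)+\varphi'(Z_t'^2)+4\re\varphi'(Z_sZ'_t)-2(z+z')^2\big)+O(\delta^3)\,.
\end{multline*}
Therefore, with $\Delta=X-Y$,
\[
 \log\frac{w(a+2,b)\,w(a,b+2)}{w(a+1,b+1)^2}=4\delta^2\big(\varphi'(\Delta_s\Delta_t)-\varphi'(\Delta_s)^2\big)+O(\delta^3)\,.
\]
There are $N'\ge J+2$ unused sites. The sum of $\Delta_s$ over them has nonnegative variance under $\varphi'$, and each term has variance at most $4$. So the covariance in parentheses is at least $-4/(N'-1)\ge-4\delta$.
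\end{proof}

We next show that $F_j$ hardly depends on which sites it uses. This is the only place where the bound on $M^{\pt}$ is needed.

\begin{lemma}\label{lem:selfaveraging}
Let $1\le j\le J$, $N\ge3J$, and $\omega\in\calS_N$. Let $F_j'$ be the copy of $F_j$ on the sites $j+1,\ldots,2j$. Then
\[
 \|F_j-F_j'\|_\omega^2\le C\eps^2\|F_j\|_\omega^2\,.
\]
\end{lemma}

\begin{proof}
For $z\in\{0,1\}^j$, let $F(z)$ be the copy of $F_j$ whose $s$-th factor uses the site $s+jz_s$. Let $\bar z$ be the antipode of $z$, and let $z^s$ be $z$ with its $s$-th bit flipped. Fourier expansion on the cube gives Enflo's inequality
\[
 \E_z\|F(z)-F(\bar z)\|_\omega^2\le\sum_{s=1}^j\E_z\|F(z)-F(z^s)\|_\omega^2\,.
\]
By invariance, the left-hand side equals $\|F_j-F'_j\|_\omega^2$. The $s$-th term on the right equals $\delta^2\|G_a\Delta G_b\|_\omega^2$. Here $\Delta=M_s-M_{s+j}$, $a+b=j-1$, and $G_a,G_b$ are products of $a$ and $b$ factors $I+\delta M_t$, on distinct sites other than $s$ and $s+j$. Since $j\delta^2\le\eps^2$, it suffices to show that
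\begin{equation}\label{eq:insertion}
 \|G_a\Delta G_b\|_\omega\le C\|F_j\|_\omega\,.
\end{equation}

Let $\bar B$ be a second copy of $B$, and let $\Omega$ be the map $\psi\mapsto\sum_ie_i\otimes e_i\otimes\psi$ from $A^{\otimes N}$ to $B\otimes\bar B\otimes A^{\otimes N}$. Then $\|G\|_\omega^2=\omega(\Omega^*G^*G\Omega)$. We let partial transposes act on $\bar B$ in place of $B$, so that $G\Omega=G^{\pt}\Omega$. If $G$ and $G'$ use disjoint sets of sites, then $G$ commutes with $G'^{\pt}$, and so
\begin{equation}\label{eq:transfer}
 GG'\Omega=G'^{\pt}G\Omega\,.
\end{equation}
Use~\eqref{eq:transfer} to move the factors of $G_b$ to $\bar B$, one at a time. This shows that $\|G_a\Delta G_b\|_\omega^2$ is the quantity $w(a,b)$ of Lemma~\ref{lem:convex} for the following data. The space $H$ consists of $B$, $\bar B$, and the two sites of $\Delta$. The operator $X$ is $M$ acting on $B$, the operator $Y$ is $M^{\pt}$ acting on $\bar B$, and $\varphi=\omega(\Omega^*\Delta\,\cdot\,\Delta\Omega)$. If $\varphi=0$, there is nothing to prove. Otherwise, since $J^2\delta^3\le1$, Lemma~\ref{lem:convex} gives
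\[
 w(a,b)\le C\max\{w(j-1,0),\,w(0,j-1)\}=C\max\{\|G_{j-1}\Delta\|_\omega^2,\,\|\Delta G_{j-1}\|_\omega^2\}\,.
\]
We have $\|\Delta G_{j-1}\|_\omega\le\|\Delta\|\,\|F_{j-1}\|_\omega$. By~\eqref{eq:transfer}, we also have $\|G_{j-1}\Delta\|_\omega\le\|\Delta^{\pt}\|\,\|F_{j-1}\|_\omega$. Both $\|\Delta\|$ and $\|\Delta^{\pt}\|$ are at most $2$, and $\|F_{j-1}\|_\omega\le\|F_j\|_\omega/(1-\delta)$. This proves~\eqref{eq:insertion}.
\end{proof}

\subsection{Conditioning}

Fix $1\le j\le J$, and call a tuple of $j$ distinct sites a \emph{block}. For Hermitian operators $X,Y$ on $A^{\otimes j}$, define
\[
 \Cov_\omega(X,Y):=\omega(X\otimes Y)-\omega(X)\omega(Y)\,,\qquad
 \alpha(\omega):=\max_{\|X\|,\|Y\|\le1}|\Cov_\omega(X,Y)|\,,
\]
where the two factors of $X\otimes Y$ act on disjoint blocks.

\begin{lemma}\label{lem:pinning}
Let $\omega\in\calS_{N+mj}$ with $N\ge2j$. There is a random state $\nu\in\calS_N$ whose mean is the restriction of $\omega$ to $N$ sites, and such that $\E\,\alpha(\nu)^2\le2j\log n/m$.
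\end{lemma}

\begin{proof}
Start from $\nu_0=\omega$. Given $\nu_i$, choose $X,Y$ attaining $\alpha(\nu_i)$, and measure $X$ on the last $j$ sites. Let $\nu_{i+1}$ be the state of the other sites, conditioned on the outcome $\xi\in[-1,1]$. It is again permutation-invariant. Let $\rho_i$ be the marginal of $\nu_i$ on a block. Conditionally on $\nu_i$, we have $\E\rho_{i+1}=\rho_i$ and
\[
 \alpha(\nu_i)=\big|\E\,\xi\tr((\rho_{i+1}-\rho_i)Y)\big|\le\E\|\rho_{i+1}-\rho_i\|_1\,.
\]
The entropy $-\tr\rho_i\log\rho_i$ thus decreases in expectation by $\E\,\mathrm D(\rho_{i+1}\|\rho_i)\ge\alpha(\nu_i)^2/2$. It always lies in $[0,j\log n]$, so $\E\,\alpha(\nu_i)^2\le2j\log n/m$ for some $i<m$. Let $\nu$ be the restriction of this $\nu_i$ to $N$ sites.
\end{proof}

After conditioning, the entries of $F_j$ may be replaced by scalars. This bounds the effect of one more factor.

\begin{lemma}\label{lem:step}
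Let $N_0=(\beta^{31}+1)J$. For $0\le j<J$ and $N\ge3J$,
\[
 W_{j+1}(N+N_0)\le(1+2\delta h+C\delta\eps)\,W_j(N)\,.
\]
\end{lemma}

\begin{proof}
For $j=0$, this follows from $\omega(\tr_BM_1)\le h\dim B$. Assume $j\ge1$, and write $F=F_j$, $F'=F'_j$, and $W=W_j(N)$. Let $\omega\in\calS_{N+N_0}$. Lemma~\ref{lem:pinning} with $m=\beta^{31}$ writes a restriction of $\omega$ as the mean of a random $\nu\in\calS_{N+J}$. Since $j\log n\le\beta^5$,
\begin{equation}\label{eq:alpha}
 \E\sqrt{\alpha(\nu)}\le2\beta^{-13/2}\,.
\end{equation}
Let $\bar F=(\nu(F_{bb'}))_{b,b'}$, a scalar matrix. We claim that
\begin{equation}\label{eq:scalar}
 \E\|F-\bar F\|_\nu^2\le C\eps^2W\,.
\end{equation}

Let $(K_i)$ list the real and imaginary parts of the entries of $F$, which are Hermitian operators on a block. Expanding $\|(F-\bar F)-(F'-\bar F)\|_\nu^2$ gives
\begin{equation}\label{eq:split}
 \|F-\bar F\|_\nu^2=\frac12\|F-F'\|_\nu^2+\sum_i\Cov_\nu(K_i,K_i)\,.
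\end{equation}
The first term is at most $C\eps^2W$ by Lemma~\ref{lem:selfaveraging}. To bound the second, we truncate. Let
\[
 S=\sum_iK_i^2=\frac12\tr_B(F^*F+FF^*)\,.
\]
The operator $F^*$ is $F$ with its sites reversed, so $S$ has expectation at most $W$ under every state in $\calS_N$. Let $\Pi$ be the spectral projection of $S$ onto $[0,\beta^4W]$, and put $\Pi^\perp=I-\Pi$ and $K_i'=\Pi K_i\Pi$. Conditioning $\nu$ on the event $\Pi^\perp$ in one block leaves an invariant state on at least $N$ sites. Therefore,
\[
 \nu(\Pi^\perp\otimes S)\le\nu(\Pi^\perp)\,W\le\beta^{-4}W\,.
\]
Now $K_i-K_i'=\Pi^\perp K_i+\Pi K_i\Pi^\perp$, and the Cauchy--Schwarz inequality gives
\[
 \Big|\sum_i\nu\big((K_i-K_i')\otimes K_i\big)\Big|\le\nu(\Pi^\perp\otimes S)^{1/2}\big(\nu(S)^{1/2}+\nu(\Pi S\Pi)^{1/2}\big)\le2\beta^{-2}W\,.
\]
The same bound holds with $\nu$ replaced by the product of its two block marginals. Thus
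\begin{equation}\label{eq:truncation}
 \Big|\sum_i\Cov_\nu(K_i-K_i',K_i)\Big|\le4\beta^{-2}W\,.
\end{equation}

For Hermitian $X,Y$, clipping the eigenvalues of $Y$ to $[-b,b]$ shows that $|\Cov_\nu(X,Y)|\le\|X\|\big(b\,\alpha(\nu)+2\nu(Y^2)/b\big)$. Optimizing over $b$ gives the bound $3\|X\|\sqrt{\alpha(\nu)\nu(Y^2)}$. Apply this to $X=\sum_ig_iK_i'$ and $Y=\sum_ig_iK_i$, and average over the Gaussians. Since $\sum_iK_i'^2\preceq\beta^4W I$, Lemma~\ref{lem:gaussian} gives $\E_g\|X\|^2\le C\beta^9W$. Also, $\E_g\,\nu(Y^2)=\nu(S)\le W$. Hence
\[
 \Big|\sum_i\Cov_\nu(K_i',K_i)\Big|\le C\beta^{9/2}\sqrt{\alpha(\nu)}\,W\,.
\]
Together with~\eqref{eq:alpha}, \eqref{eq:split}, and~\eqref{eq:truncation}, this proves~\eqref{eq:scalar}.

Let $Z=M_{j+1}-hI$, and let $\rho$ be the marginal of $\nu$ on one site. By the definition of $h$,
\[
 \nu(\tr_B\bar F^*Z\bar F)=\tr\big((\bar F\bar F^*\otimes\rho)(M-hI)\big)\le0\,.
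\]
Since $\|Z\|\le2$ and $\|\bar F\|_\nu\le\|F\|_\nu\le\sqrt W$, it follows that $\nu(\tr_BF^*ZF)\le4\sqrt W\,\|F-\bar F\|_\nu$. Averaging over $\nu$ and using~\eqref{eq:scalar}, we get $\omega(\tr_BF^*ZF)\le C\eps W$. Finally,
\[
 \|F_{j+1}\|_\omega^2\le(1+2\delta h+\delta^2)\|F\|_\omega^2+2\delta\,\omega(\tr_BF^*ZF)\le(1+2\delta h+C\delta\eps)W\,.\qedhere
\]
\end{proof}

\subsection{Proofs of the convergence theorems}

\begin{proof}[Proof of Theorem~\ref{thm:definetti}]
Let $N\ge\beta^{40}$, so that $N\ge3J+JN_0$. Iterating Lemma~\ref{lem:step} gives
\[
 \log W_J(N)\le\log n+2\beta h+C\beta\eps\,.
\]
Let $\lambda$ be the top eigenvalue of $\frac1N\sum_sM_s$. Averaging the state of a top eigenvector over permutations of the sites, we obtain an invariant state $\varphi$ on $B\otimes A^{\otimes N}$ with $\varphi(M_1)=\lambda$. Put $w_j=\varphi(F_j^*F_j)$. Then $w_0=1$ and $w_1\ge1+2\delta\lambda$. By Lemma~\ref{lem:convex} with $X=M$ and $Y=0$, and by~\eqref{eq:parameters},
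\[
 \log w_J\ge J\log w_1-CJ^2\delta^3\ge2\beta\lambda-C\,.
\]
Every positive operator $G$ on $B\otimes A^{\otimes N}$ satisfies $G\preceq(\dim B)\,I\otimes\tr_BG$, as one sees by averaging $G$ over the $(\dim B)^2$ Weyl unitaries of $B$. So $w_J\le nW_J(N)$. Comparing the two bounds gives $2\beta(\lambda-h)\le2\log n+C\beta\eps+C$, and hence $\lambda\le h+C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
We use induction on $r$. For $r=1$, the two ends of~\eqref{eq:sandwich} coincide. Let $r\ge2$ and $\|T\|_{\fl}=1$. Let $\ell_0$ be a level that suffices for order $2r-2$ and accuracy $\eps/2$. Take $B=\C^n$, $A=(\C^n)^{\otimes\ell_0}$, and
\[
 M=\sum_{b,b'}e_be_{b'}^\top\otimes K_{\ell_0}\big(T[e_b\otimes e_{b'}]\big)\,.
\]
This operator is an average of copies of the flattening of $T$, so $\|M\|\le1$. By the symmetry of $T$, we have $M^{\pt}=M$.

Let $y=u+iv$ be a unit vector in $B$, with $u,v$ real. Compressing $M$ to $y\otimes A$ gives $K_{\ell_0}(T[u\otimes u])+K_{\ell_0}(T[v\otimes v])$. We have $\|T[u\otimes u]\|_{\fl}\le|u|^2$, and $\|T[u\otimes u]\|_{\inj}\le|u|^2\|T\|_{\inj}$ by Lemma~\ref{lem:tensors}. The same holds for $v$. The induction hypothesis therefore gives $h(\pm M)\le\|T\|_{\inj}+\eps/2$.

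By Theorem~\ref{thm:definetti}, we have $\|\frac1N\sum_sM_s\|\le\|T\|_{\inj}+\eps$ for some $N\le(C\eps^{-1}\ell_0\log n)^{40}$. For $\ell\ge N\ell_0+1$, regard $\frac1N\sum_sM_s$ as an operator on $(\C^n)^{\otimes\ell}$. The average of its conjugates under all permutations of the $\ell$ slots is $K_\ell(T)$. So $K_\ell(T)$ obeys the same bound.
\end{proof}

\section{The Kikuchi Trade-off for Spread Tensors}\label{sec:tradeoff}

In this section, we prove Theorems~\ref{thm:tradeoff} and~\ref{thm:csp}. Let $T$ be $\ell$-spread on $\calX$, with $r\ge2$, and put
\[
 f(x)=\langle T,x^{\otimes2r}\rangle\,,\qquad H_x=T[x^{\otimes(2r-2)}]\,,\qquad\text{so that}\quad\nabla f(x)=2rH_xx\,.
\]
The cases $j=1,2$ of Definition~\ref{def:spread} give
\begin{equation}\label{eq:hessian}
 \|H_x\|\le1\qquad\text{and}\qquad\|H_x\|_F^2\le\ell\qquad\text{for all }x\in\calX\,.
\end{equation}
The plan is to compute a short list of vectors that approximates every gradient of $f$ on $\calX$. Fix $0<\gamma\le1/2$.

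\subsection{Estimating the gradient}

The vector $H_xx$ has $2r-1$ arguments. In any two-sided form for it, one side has $r$ of them. Counting the output index, its second moment then has $r+1$ open slots, which is one more than we control. We fix this by passing the last argument through a long product of filters. Each filter preserves the large eigenspaces of $H_x$ and damps the noise in the other directions.

\begin{lemma}\label{lem:gradient}
There are two-sided forms $P_1,\ldots,P_n$, with a common labeling of $k\le(r\gamma^{-1}\log n)^C$ arguments, and an integer $L$ with $k\le L\le\ell\,(r\gamma^{-1}\log n)^C$, such that for all $x\in\calX$,
\[
 \big|(P_a(x,\ldots,x))_{a\le n}-H_xx\big|\le\gamma\qquad\text{and}\qquad\sum_aV_L(P_a,x)\le12\,.
\]
\end{lemma}

\begin{proof}
Let $t=\lceil\log_2n\rceil\ge2$, $m=\lceil t^2/\gamma^2\rceil$, and $L=\lceil24r\ell mt\rceil$. A \emph{link} is a symmetric matrix $\mathsf H=T[u_1\otimes\cdots\otimes u_{2r-2}]$ with $r-1$ left and $r-1$ right arguments. A \emph{filter} is a matrix
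\[
 \mathsf\Phi=I-(I-\mathsf H_1\mathsf H_2)(I-\mathsf H_3\mathsf H_4)\cdots(I-\mathsf H_{2m-1}\mathsf H_{2m})
\]
built from $2m$ links. Define
\[
 P=(P_1,\ldots,P_n)=\mathsf H_0\,\mathsf\Phi_t\cdots\mathsf\Phi_1\,u_0\,,
\]
where $u_0$ is a left argument and every link has its own arguments. Then $P$ is affine in each of its $k=(2mt+1)(2r-2)+1\le L$ arguments.

Fix $x\in\calX$, and write $H=H_x$ and $\Phi=I-(I-H^2)^m$. By~\eqref{eq:hessian}, we have $0\preceq\Phi\preceq I$ and $\|\Phi\|_F^2\le\tr\Phi\le m\ell$. Moreover, $P(x,\ldots,x)=H\Phi^tx$, and
\[
 \|H-H\Phi^t\|\le\max_{|\lambda|\le1}t|\lambda|(1-\lambda^2)^m\le t/\sqrt m\le\gamma\,.
\]
This is the first assertion.

Now consider either experiment of Definition~\ref{def:twosided}. For a random matrix $X$ with centered part $X_\circ=X-\E X$, let
\[
 v(X)=\max\{\|\E X_\circ^\top X_\circ\|,\ \|\E X_\circ X_\circ^\top\|\}\,.
\]
Suppose that $X,Y$ are independent and their means are contractions. The centered part of $XY$ is $X_\circ\E Y+(\E X)Y_\circ+X_\circ Y_\circ$, and the cross terms between these three matrices have mean zero. So
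\begin{equation}\label{eq:product}
 1+v(XY)\le(1+v(X))(1+v(Y))\,.
\end{equation}
A link has mean $H$ and exactly $r-1$ noisy arguments. For a unit vector $z$, the spread condition gives
\[
 \E|(\mathsf H-H)z|^2=\sum_{s=1}^{r-1}\binom{r-1}s\Big(\frac6L\Big)^s\big\|T[z\otimes x^{\otimes(2r-2-s)}]\big\|_F^2\le\Big(1+\frac{6\ell}L\Big)^{r-1}-1\,.
\]
Thus $1+v(\mathsf H)\le e^{1/(4mt)}$. By~\eqref{eq:product}, a filter has mean $\Phi$ and satisfies $1+v(\mathsf\Phi)\le e^{1/(2t)}\le3/2$. Let $G_i=\mathsf\Phi_i\cdots\mathsf\Phi_1$, with $G_0=I$. By~\eqref{eq:product} again, both $\E G_iG_i^\top$ and $\E G_i^\top G_i$ have norm at most $e^{1/2}\le2$ for $i\le t$. Splitting $\mathsf\Phi_i$ into its mean and its centered part,
\[
 \E\|G_i\|_F^2\le\E\|\Phi G_{i-1}\|_F^2+v(\mathsf\Phi_i)\,\E\|G_{i-1}\|_F^2\le2m\ell+\tfrac12\E\|G_{i-1}\|_F^2\,.
\]
Hence $\E\|G_t\|_F^2\le4m\ell+2^{-t}n\le5m\ell$. In either experiment, it follows that
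\[
 \E|G_tu_0|^2\le\E|G_tx|^2+\frac6L\,\E\|G_t\|_F^2\le3\,.
\]
Since $\|\E\mathsf H_0^2\|\le2$, we conclude that $\E|P|^2\le6$ in each of the two experiments.
\end{proof}

\subsection{Listing the values of an estimator}

\begin{lemma}\label{lem:list}
Let $K_1,\ldots,K_n$ be symmetric $D\times D$ matrices, with $D\ge2$. In time $\exp(C\gamma^{-8}\log D\log(n/\gamma))$, one can compute a list of vectors in $\R^n$ with the following property. For every unit vector $\psi$, the vector $(\langle\psi,K_a\psi\rangle)_a$ is within distance $\gamma\,(1+2\sum_a|K_a\psi|^2)$ of the list.
\end{lemma}

\begin{proof}
Let $R=\gamma^{-2}$ and $S=\sum_aK_a^2$. Let $\Pi$ be the spectral projection of $S$ onto $[0,R]$, and put $K_a'=\Pi K_a\Pi$. With $V=\langle\psi,S\psi\rangle$, we have $|\Pi^\perp\psi|\le\gamma\sqrt V$ and
\[
 \langle\psi,(K_a-K'_a)\psi\rangle=\langle\Pi^\perp\psi,K_a\psi\rangle+\langle K_a\Pi\psi,\Pi^\perp\psi\rangle\,.
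\]
As a vector indexed by $a$, this has norm at most $2\gamma V$. Write $w(\sigma)=(\tr\sigma K_a')_a$ for a density matrix $\sigma$. It remains to approximate $w(\rho)$ within $\gamma$, where $\rho=\psi\psi^\top$.

Let $\clip$ be the projection of $\R$ onto $[-1,1]$. A \emph{test} is a matrix $\pm\clip(K_a'/b)$, where $a\le n$ and $b$ is a power of two in $[(2n)^{-1/2},6\gamma^{-3}]$. Let $\theta=\gamma^4/8$. We claim that if $|w(\rho)-w(\sigma)|>\gamma$, then $\tr(\rho-\sigma)Z\ge\theta$ for some test $Z$.

Put $d_a=|w_a(\rho)-w_a(\sigma)|$ and $s_a=\tr(\rho+\sigma)K_a'^2+R/n$. Then $d_a^2\le2s_a$ and $\sum_as_a\le3R$. So some index $a$ satisfies $d_a^2\ge\gamma^2s_a/(3R)$. Choose a power of two $b\in[s_a/d_a,2s_a/d_a]$. The preceding inequalities place it in the allowed range. Since $|y-b\clip(y/b)|\le y^2/(4b)$ for all real $y$,
\[
 \big|\tr(\rho-\sigma)\clip(K_a'/b)\big|\ge\frac1b\Big(d_a-\frac{s_a}{4b}\Big)\ge\frac{3d_a^2}{8s_a}\ge\theta\,.
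\]
This proves the claim.

Given such a test, let $\sigma'$ be the density matrix proportional to $\exp(\log\sigma+\theta Z)$. By the Golden--Thompson inequality and Hoeffding's lemma,
\[
 \mathrm D(\rho\|\sigma')-\mathrm D(\rho\|\sigma)\le-\theta\tr\rho Z+\log\tr\sigma e^{\theta Z}\le-\theta\tr(\rho-\sigma)Z+\frac{\theta^2}2\le-\frac{\theta^2}2\,.
\]
Starting from $\sigma=I/D$, where $\mathrm D(\rho\|\sigma)\le\log D$, there can be at most $2\theta^{-2}\log D$ such updates. So it suffices to list $w(\sigma)$ for all $\sigma\propto\exp(\theta(Z_1+\cdots+Z_i))$, where $Z_1,\ldots,Z_i$ are tests and $0\le i\le2\theta^{-2}\log D$. This list does not depend on $\psi$, and it can be computed in the stated time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Apply Lemma~\ref{lem:estimator} to the forms of Lemma~\ref{lem:gradient}, and then apply Lemma~\ref{lem:list} to $\widehat P_1,\ldots,\widehat P_n$. Here $\log D=kL\log(n+2)$. In time $\exp(\ell\,(r\gamma^{-1}\log n)^C)$, we obtain a list that contains, for every $x\in\calX$, a vector within $C\gamma$ of $H_xx$. The algorithm computes $\proj_\calX(2rw/\eps)$ for each $w$ in the list, and returns the point with the largest value of $f$.

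Let $x^*$ maximize $f(x)-\frac\eps2|x|^2$ over $\calX$, so that $f(x^*)\ge\max_\calX f-\eps/2$. First-order optimality says that $\langle\nabla f(x^*)-\eps x^*,x-x^*\rangle\le0$ for all $x\in\calX$. Equivalently,
\[
 x^*=\proj_\calX\big(2rH_{x^*}x^*/\eps\big)\,.
\]
Projections are $1$-Lipschitz, so one of the candidates is within $Cr\gamma/\eps$ of $x^*$. By~\eqref{eq:hessian}, $f$ is $2r$-Lipschitz on $\calX$. Taking $\gamma=c\eps^2/r^2$ concludes the proof.
\end{proof}

\subsection{Applications to constraint satisfaction}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
We work in $\R^{[n]\times[q]}$. Let $\calX$ consist of the vectors $z/\sqrt n$ such that $(z_{a,\sigma})_{\sigma\in[q]}$ is a probability vector for every $a\in[n]$. This is a convex subset of the unit ball, and projection onto it takes polynomial time. Define $T$ by giving the index $((a_1,\sigma_1),\ldots,(a_{2r},\sigma_{2r}))$ the entry
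\[
 n^r\,\mu(e)\,\phi_e(\sigma)/(2r)!\qquad\text{if }e=\{a_1,\ldots,a_{2r}\}\text{ has size }2r\,,
\]
and the entry $0$ otherwise. Then $\langle T,(z/\sqrt n)^{\otimes2r}\rangle$ is the expected value of an assignment drawn from the product distribution $z$. Its maximum over $\calX$ is the optimum of the instance, and any $z$ can be rounded without loss by the method of conditional expectations.

Fix $x\in\calX$ and $1\le j\le r$. Let $\bar\mu(a,Q)$ be the probability that a uniformly random ordering of $e\sim\mu$ begins with $a$, followed by the $j$-tuple $Q$. The linear map $v\mapsto T[v\otimes x^{\otimes(2r-1-j)}]$ has columns indexed by $a$ and a letter, and rows indexed by $Q$ and $j$ letters. Its entries lie between $0$ and $n^{(j+1)/2}\bar\mu(a,Q)$. Its squared norm is at most the largest column sum times the largest row sum. By~\eqref{eq:codegree}, this is at most
\[
 n^{j+1}\cdot q^j\,\frac\kappa n\cdot q\,\frac\kappa n\Big(\frac\ell n\Big)^{j-1}\le\kappa^2q^{2r}\ell^{\,j-1}\,.
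\]
So $T/(\kappa q^r)$ is $\ell$-spread on $\calX$. Apply Theorem~\ref{thm:tradeoff} with accuracy $\eps/(\kappa q^r)$.
\end{proof}

\begin{remark}\label{rem:eth}
Under the exponential time hypothesis and by the PCP theorem of~\cite{Din07}, there is a constant $\eps>0$ for which approximating Max-3SAT within $\eps$ takes time $\exp(\ell^{1-o(1)})$, on instances with $\ell$ variables that each occur in $O(1)$ clauses. Pad each clause to arity $2r$ with fresh variables. Replace each variable by $\Theta(n/\ell)$ copies, and each clause by all of its lifts to the copies. The optimum is unchanged, because an assignment to the copies has the value of a product distribution on the original variables. The new instance satisfies~\eqref{eq:codegree} with $\kappa=C_r$. So for $\ell=n^a$ with $0<a<1$, the exponent in Theorem~\ref{thm:csp} cannot be improved to $\ell^{1-\eta}$ for any $\eta>0$.
\end{remark}

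\section{Concentration of Gaussian Tensor Series}\label{sec:type}

In this section, we prove Theorem~\ref{thm:type}. Lemma~\ref{lem:estimator} allows us to apply the Hardy--Littlewood inequality to only half of the slots.

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Let $\rho=n^{1/2-1/p}$, so that $|y|\le\rho$ whenever $\|y\|_p\le1$. Let $L=2r\lceil\rho^2\rceil$. Consider the two-sided forms
\[
 P_i(u_1,\ldots,u_{2r})=\langle T_i,\rho u_1\otimes\cdots\otimes\rho u_{2r}\rangle\,,
\]
with $r$ left and $r$ right arguments. For $\|y\|_p\le1$ and $x=y/\rho$,
\[
 V_L(P_i,x)=2\sum_{j=0}^r\binom rj\Big(\frac{6\rho^2}L\Big)^j\big\|T_i[y^{\otimes(2r-j)}]\big\|_F^2\,.
\]
By polarization, $T_i[y^{\otimes(2r-j)}]$ is a $j$-linear form of norm at most $C_r\|T_i\|_p$ on $\ell_p^n$. Since $p\ge2r\ge2j$, Lemma~\ref{lem:tensors} bounds its Frobenius norm by $C_r\|T_i\|_p$. Lemma~\ref{lem:estimator} then gives
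\[
 \langle\psi_x,S\psi_x\rangle\le V:=C_r\sum_i\|T_i\|_p^2\,,\qquad\text{where }S=\sum_i\widehat P_i^{\,2}\,.
\]
Consequently, for every $\theta>0$,
\[
 \sum_ig_i\langle T_i,y^{\otimes2r}\rangle=\Big\langle\psi_x,\sum_ig_i\widehat P_i\,\psi_x\Big\rangle\le\lambda_{\max}\Big(\sum_ig_i\widehat P_i-\frac\theta2S\Big)+\frac{\theta V}2\,.
\]
The right-hand side does not depend on $y$. By Lemma~\ref{lem:gaussian} and the best choice of $\theta$, the expected maximum over $y$ of the left-hand side is at most $\sqrt{2V\log D}$. The same holds with $-g$ in place of $g$, and both maxima are nonnegative. Hence $\E\|\sum_ig_iT_i\|_p\le2\sqrt{2V\log D}$. Since $\log D=2rL\log(n+2)\le C_r\rho^2\log n$, the theorem follows.
\end{proof}

{\small
\begin{thebibliography}{BKNPW26}

\bibitem[ACHKN18]{ACHKN18}
S.~Aaronson, X.~Chen, E.~Hazan, S.~Kale, and A.~Nayak.
Online learning of quantum states. In \emph{NeurIPS}, 2018.

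\bibitem[Ade25]{Ade25}
I.~Aden-Ali.
On the injective norm of sums of random tensors and the moments of Gaussian chaoses. Preprint, 2025.

\bibitem[AJT19]{AJT19}
V.~L. Alev, F.~G. Jeronimo, and M.~Tulsiani.
Approximating constraint satisfaction problems on high-dimensional expanders. In \emph{FOCS}, 2019.

\bibitem[AKK99]{AKK99}
S.~Arora, D.~Karger, and M.~Karpinski.
Polynomial time approximation schemes for dense instances of NP-hard problems. \emph{J. Comput. System Sci.}, 58, 1999.

\bibitem[Ban38]{Ban38}
S.~Banach.
\"Uber homogene Polynome in $(L^2)$. \emph{Studia Math.}, 7, 1938.

\bibitem[BCY11]{BCY11}
F.~G. S.~L. Brand\~ao, M.~Christandl, and J.~Yard.
Faithful squashed entanglement. \emph{Comm. Math. Phys.}, 306, 2011. Erratum: 316, 2012.

\bibitem[BG20]{BG20}
J.~Bri\"et and S.~Gopi.
Gaussian width bounds with applications to arithmetic progressions in random settings. \emph{Int. Math. Res. Not.}, 2020.

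\bibitem[BGJLR25]{BGJLR25}
A.~S. Bandeira, S.~Gopi, H.~Jiang, K.~Lucca, and T.~Rothvoss.
Tensor concentration inequalities: a geometric approach. In \emph{STOC}, 2025.

\bibitem[BH13]{BH13}
F.~G. S.~L. Brand\~ao and A.~W. Harrow.
Quantum de Finetti theorems under local measurements with applications. In \emph{STOC}, 2013.

\bibitem[BKNPW26]{BKNPW26}
A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang.
Convergence of Kikuchi matrices to $\Gamma$-independent and $q$-Gaussian limits. arXiv:2610.02008, 2026.

\bibitem[BKS14]{BKS14}
B.~Barak, J.~A. Kelner, and D.~Steurer.
Rounding sum-of-squares relaxations. In \emph{STOC}, 2014.

\bibitem[BKS17]{BKS17}
B.~Barak, P.~K. Kothari, and D.~Steurer.
Quantum entanglement, sum of squares, and the log rank conjecture. In \emph{STOC}, 2017.

\bibitem[CD16]{CD16}
S.~Chatterjee and A.~Dembo.
Nonlinear large deviations. \emph{Adv. Math.}, 299, 2016.

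\bibitem[CKMR07]{CKMR07}
M.~Christandl, R.~K\"onig, G.~Mitchison, and R.~Renner.
One-and-a-half quantum de Finetti theorems. \emph{Comm. Math. Phys.}, 273, 2007.

\bibitem[Din07]{Din07}
I.~Dinur.
The PCP theorem by gap amplification. \emph{J. ACM}, 54, 2007.

\bibitem[dT23]{dT23}
T.~d'Orsi and L.~Trevisan.
A Ihara--Bass formula for non-Boolean matrices and strong refutations of random CSPs. In \emph{CCC}, 2023.

\bibitem[FLP16]{FLP16}
D.~Fotakis, M.~Lampis, and V.~Th. Paschos.
Sub-exponential approximation schemes for CSPs: from dense to almost sparse. In \emph{STACS}, 2016.

\bibitem[GKM22]{GKM22}
V.~Guruswami, P.~K. Kothari, and P.~Manohar.
Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. In \emph{STOC}, 2022.

\bibitem[Has20]{Has20}
M.~B. Hastings.
Classical and quantum algorithms for tensor principal component analysis. \emph{Quantum}, 4:237, 2020.

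\bibitem[HM13]{HM13}
A.~W. Harrow and A.~Montanaro.
Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{J. ACM}, 60, 2013.

\bibitem[KdW04]{KdW04}
I.~Kerenidis and R.~de Wolf.
Exponential lower bound for 2-query locally decodable codes via a quantum argument. \emph{J. Comput. System Sci.}, 69, 2004.

\bibitem[KM24]{KM24}
P.~K. Kothari and P.~Manohar.
An exponential lower bound for linear 3-query locally correctable codes. In \emph{STOC}, 2024.

\bibitem[KX26]{KX26}
P.~K. Kothari and J.~Xu.
Smooth trade-off for tensor PCA via sharp bounds for Kikuchi matrices. In \emph{SODA}, 2026.

\bibitem[LW14]{LW14}
K.~Li and A.~Winter.
Relative entropy and squashed entanglement. \emph{Comm. Math. Phys.}, 326, 2014.

\bibitem[PP81]{PP81}
T.~Praciano-Pereira.
On bounded multilinear forms on a class of $\ell^p$ spaces. \emph{J. Math. Anal. Appl.}, 81, 1981.

\bibitem[RRS17]{RRS17}
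P.~Raghavendra, S.~Rao, and T.~Schramm.
Strongly refuting random CSPs below the spectral threshold. In \emph{STOC}, 2017.

\bibitem[SH26]{SH26}
A.~Schmidhuber and M.~B. Hastings.
The Kikuchi hierarchy is sharp for $k$XOR. arXiv:2607.29672, 2026.

\bibitem[Tro12]{Tro12}
J.~A. Tropp.
User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12, 2012.

\bibitem[WEM19]{WEM19}
A.~S. Wein, A.~El Alaoui, and C.~Moore.
The Kikuchi hierarchy and tensor PCA. In \emph{FOCS}, 2019.

\end{thebibliography}
}

\end{document}
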